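\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{\mathsf{M}}
\newcommand{\NN}{\mathsf{N}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Sh}{\mathbb{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\yt}{\widetilde{y}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\DeclareMathOperator{\td}{Td}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}

\title{The symplectic Petrie conjecture in all dimensions}
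\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\M$ be a compact symplectic manifold of dimension $2n$ with a nontrivial
Hamiltonian circle action and the even Betti numbers of $\C P^n$. We prove that
if $\M$ has the integral cohomology ring of $\C P^n$, or of an odd-dimensional
quadric, then its Chern classes and isotropy weights are those of a linear
action on that space. This settles the symplectic Petrie conjecture in every
dimension, with no positivity condition and no assumption on the fixed set.
We also prove that the index of $\M$ is $n+1$, $n$, or at most $(n+1)/2$,
and the last bound is attained. The proof combines a convexity estimate for
the weights with a study of the shift operators on equivariant quantum cohomology.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Petrie \cite{P} conjectured that a homotopy $\C P^n$ with a nontrivial smooth
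circle action has the Pontrjagin classes of $\C P^n$. This is known for
$n\le 4$ \cite{De,Ja}, and in the presence of an invariant almost complex
structure whose first Chern class is at least $n+1$ times a generator \cite{H1}.
Tolman \cite{T} proposed to study the problem for symplectic manifolds, in the
following setting.
\begin{itemize}
\item[$(*)$] $(\M,\omega)$ is a compact connected symplectic manifold of
dimension $2n$ with a nontrivial Hamiltonian $S^1$-action, and $b_{2i}(\M)=1$
for $0\le i\le n$.
\end{itemize}
For a discrete fixed set, the condition on the Betti numbers says that there
are exactly $n+1$ fixed points. Rescale $\omega$ so that it represents a class
$y\in H^2(\M;\Z)$ generating this group modulo torsion. The \emph{index} $k$
and the \emph{degree} $d$ are the integers defined by
\[
\cc_1(\M)=k\,y\quad\text{modulo torsion},\qquad d=\int_\M y^n .
\]
Tolman asked whether, under $(*)$, the ring $H^*(\M;\Z)$ determines the total
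Chern class. The central case is the \emph{symplectic Petrie conjecture},
which predicts a positive answer to the next question. It is stated explicitly,
for isolated fixed points, in \cite{Li}, where the analogue for quadrics is
also raised.

\begin{question}\label{q}
If $\M$ satisfies $(*)$ and $H^*(\M;\Z)=\Z[y]/(y^{n+1})$, is
$\cc(\M)=(1+y)^{n+1}$?
\end{question}

The answer is yes in dimension $6$ \cite{T}. In dimension $8$ with five fixed
points, Godinho and Sabatini \cite[Theorem 1.3]{GS} proved that the index
(called $C_1$ there), the cohomology ring, the total Chern class and the weights
are all standard as soon as one of them is, and that this is equivalent to a
positivity condition. Jang and Tolman \cite{JT} then showed that this condition
always holds in that case. In arbitrary dimension, the available results either
restrict the number of fixed components, as in \cite{LT}, or start from
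information on the tangent bundle. For instance, the weights are standard when
there are $n+1$ fixed points and $k$ is \emph{assumed} to be $n+1$ or $n$
\cite{H2,Li}. Our main result needs no assumption of either kind.

\begin{theorem}\label{main}
If $\M$ satisfies $(*)$, then exactly one of the following holds.
\begin{itemize}
\item[(A)] $k=n+1$ and $d=1$. Moreover $\cc(\M)=(1+y)^{n+1}$ in $H^*(\M;\Q)$, and
the weights at the fixed components are those of a linear action on $\C P^n$.
\item[(B)] $k=n$, $d=2$, and $n\ge3$ is odd. Moreover
$\cc(\M)=(1+y)^{n+2}/(1+2y)$ in $H^*(\M;\Q)$, and the weights at the fixed
components are those of a linear action on the quadric $Gr_2^+(\R^{n+2})$.
\item[(C)] $1\le k\le (n+1)/2$, $n\ge 3$, and $d>\sqrt{n+1}\;e^{(n+1)/200}$.
In particular $d\ge3$.
\end{itemize}
\end{theorem}

The upper bound on $k$ in (C) is attained by the Fano threefold $V_5$
($n=3$, $k=2$; see \cite{M}) and by a coadjoint orbit of $G_2$ ($n=5$, $k=3$).
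The constant $200$ has not been optimized. Question~\ref{q} and its analogue
for quadrics are answered at once.

\begin{corollary}\label{petrie}
Let $(\M,\omega)$ be a compact symplectic manifold with a nontrivial symplectic
circle action.
\begin{itemize}
\item[(i)] If $\M$ has the integral cohomology ring of $\C P^n$, then
$\cc(\M)=(1+y)^{n+1}$. In particular, its total Pontrjagin class is
$(1+y^2)^{n+1}$.
\item[(ii)] If $\M$ has the integral cohomology ring of $Gr_2^+(\R^{n+2})$ with
$n\ge3$ odd, then $\cc(\M)=(1+y)^{n+2}/(1+2y)$.
\end{itemize}
In both cases the weights are those of a linear action.
\end{corollary}

The equivalences of Godinho and Sabatini also extend to every dimension.

\begin{corollary}\label{equiv}
For a Hamiltonian circle action with $n+1$ fixed points on a compact connected
symplectic manifold of dimension $2n$, the following are equivalent:
\textup{(i)} $k=n+1$;
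\textup{(ii)} $H^*(\M;\Z)=\Z[y]/(y^{n+1})$;
\textup{(iii)} $\cc(\M)=(1+y)^{n+1}$;
\textup{(iv)} the weights are those of a linear action on $\C P^n$.
\end{corollary}

We do not classify the manifolds in case (C), so Tolman's question is not
settled here for degree $d\ge3$. Our methods do not apply to smooth actions
that preserve no symplectic form.

The article is organized as follows. Section~\ref{BM} compares the weights with
the differences of critical values of the moment map, and states the one result
on holomorphic curves that we use, the existence of shift operators
\cite{GMP,LJ}. The next two sections contain the new ideas.
In Section~\ref{lower} we show that a small degree forces $k>(n+1)/2$.
In Section~\ref{gap} we show that $k>(n+1)/2$ forces $k\in\{n,n+1\}$.
Section~\ref{class} treats these two values for arbitrary fixed sets, by
extending Hattori's method, and ends with the proofs of the statements above.

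\section{Background material}\label{BM}

Throughout, $\M$ satisfies $(*)$, $\psi$ is the moment map, and $N=n+1$.
Cohomology is rational unless stated otherwise.

\subsection{Equivariant cohomology}
Write $H^*_{S^1}(pt)=\Q[x]$, so that the representation $t^w$ of weight $w$ has
first Chern class $wx$. For a fixed component $F$, let $2n_F$ be its dimension,
$\NN_F=\bigoplus_{w\neq0}\NN_w$ the weight decomposition of its normal bundle,
and $\Gamma_F$ the sum of its weights. The nonzero weights at the minimum of
$\psi$ are positive.

We use the following facts about any compact Hamiltonian $S^1$-manifold $Z$
(see \cite{Ki} and \cite[Section 2]{T}). The moment map is a perfect Morse--Bott
function. The module $H^*_{S^1}(Z)$ is free over $\Q[x]$, reduces to $H^*(Z)$
modulo $x$, and injects into the equivariant cohomology of the fixed set.
Finally,
\begin{itemize}
\item[(K)] if a class vanishes on every fixed component $F'$ with
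$\psi(F')<\psi(F)$, then its restriction to $F$ is a multiple of the equivariant
Euler class of the negative normal bundle of $F$. This Euler class is not a
zero divisor.
\end{itemize}

The obstruction to extending $y$ to an integral equivariant class lies in the
torsion-free group $H^2(BS^1;H^1(\M;\Z))$. It vanishes because
$[\omega-\psi x]$ is a real extension. By \cite{HY} there is therefore an
equivariant line bundle $\LL$ whose equivariant Chern class $\yt$ extends $y$.
After translating $\psi$ we have
\[
\yt|_F=y-a_Fx,\qquad a_F:=\psi(F)\in\Z .
\]
Write $\cc_1^{S^1}(\M)=k\yt+\gamma x$. Then
\begin{equation}\label{Gamma}
\Gamma_F=\gamma-ka_F ,
\end{equation}
and in particular $\gamma\in\Z$. Since $\Gamma_F$ is positive at the minimum and
negative at the maximum, $k\ge1$. Thus $\M$ is monotone.

Each $F$ has $b_{2i}(F)\ge 1$ for $0\le i\le n_F$, and perfection gives
$b_{2i}(F)\le1$. Hence $H^{\mathrm{ev}}(F)=\Q[y]/(y^{n_F+1})$ and
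$\sum_F(n_F+1)=N$. Let
\[
a_0\le a_1\le\dots\le a_n
\]
be the list in which each $F$ contributes $n_F+1$ copies of $a_F$. The class
$\prod_j(\yt+a_jx)$ vanishes on the fixed set, and $1,\yt,\dots,\yt^{\,n}$ is a
$\Q[x]$-basis of the even part of $H^*_{S^1}(\M)$. So
\begin{equation}\label{ring}
H^{\mathrm{ev}}_{S^1}(\M)=\Q[x,\yt]\Big/\prod_{j=0}^n(\yt+a_jx),
\qquad
\int_\M f(\yt)=d\sum\Res\frac{f(v)\,dv}{\prod_j(v+a_jx)} .
\end{equation}
Here $f\in\Q[x][v]$ and the sum is over the poles $v=-a_jx$. The second formula
need only be checked on $1,v,\dots,v^n$, where it is clear.

\subsection{Weights and differences of critical values}
Let $W_F^+$ and $W_F^-$ be the multisets of absolute values of the positive and
of the negative weights at $F$. We compare them with the multisets
\[
B_F^{\pm}=\{\,|a_j-a_F| : \pm(a_j-a_F)>0\,\},
\]
with which they coincide for a linear action on $\C P^n$. Put
\[
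\varepsilon_F^\pm=\sum_{b\in B_F^\pm}b-\sum_{w\in W_F^\pm}w,
\qquad
\rho_F^\pm=\prod_{b\in B_F^\pm}b\Big/\prod_{w\in W_F^\pm}w .
\]
The next lemma applies the argument of \cite[Section 3]{T} to all isotropy
submanifolds. It is a one-sided version of the integrality of Hattori's
functions $\varphi_i(t)$ \cite{H2}.

\begin{lemma}\label{count}
For each fixed component $F$ and each sign, the following hold.
\begin{itemize}
\item[(i)] $|W_F^\pm|=|B_F^\pm|$, and $F$ is the only fixed component at level $a_F$.
\item[(ii)] $\varepsilon_F^\pm\ge0$, and $\rho_F^\pm$ is a positive integer dividing $d$.
\item[(iii)] If $\varepsilon_F^\pm=0$, then
$\ch(\NN_w)=\#\{j: a_j-a_F=w\}\,e^y$ in $H^*(F)$ whenever $\pm w>0$.
\end{itemize}
\end{lemma}

\begin{proof}
For $m\ge1$ set
\[
\nu^\pm(m)=\#\{b\in B^\pm_F: m\mid b\}-\#\{w\in W_F^\pm: m\mid w\}.
\]
Let $Z$ be the component of $\M^{\Z_m}$ containing $F$. The group $\Z_m$ acts on
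$\LL|_Z$ through a single character, so $a_{F'}\equiv a_F \pmod m$ for every
fixed component $F'\subset Z$. Hence the product of the classes $\yt+a_jx$, over
all $j$ with $a_j<a_F$ and $a_j\equiv a_F \pmod m$, vanishes on the fixed
components of $Z$ below $F$. By (K), applied to $Z$,
\begin{equation}\label{mult}
\prod_{b\in B_F^-,\ m\mid b}(y-bx)\quad\text{is a multiple of}\quad
\prod_{w<0,\ m\mid w}e^{S^1}(\NN_w).
\end{equation}
The left side is nonzero, so $\nu^-(m)\ge0$. Reversing the action gives the same
statements for the sign $+$.

For $m=1$ we obtain
\[
n-n_F=|W_F^-|+|W_F^+|\le |B_F^-|+|B_F^+|=N-\#\{j:a_j=a_F\}\le n-n_F,
\]
which proves (i). Next, $\varepsilon_F^\pm=\sum_m\phi(m)\nu^\pm(m)\ge0$, where
$\phi$ is Euler's function. The exponent of a prime $p$ in $\rho_F^\pm$ is
$\sum_{i\ge1}\nu^\pm(p^i)\ge0$. By (i), the multiple in \eqref{mult} for $m=1$
is the scalar $\rho_F^-$. Choosing $i$ with $a_i=a_F$, the localization formula
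\cite{AB,BV} gives
\[
d=\int_\M\prod_{j\ne i}(\yt+a_jx)=\rho_F^-\rho_F^+\int_Fy^{n_F}.
\]
This proves (ii).

If $\varepsilon_F^-=0$, then every $\nu^-(m)$ vanishes. So $W_F^-=B_F^-$, and the
two classes in \eqref{mult} are equal for every $m$. Descending induction on $m$
gives $e^{S^1}(\NN_{-m})=(y-mx)^r$, where $r$ is the multiplicity of $m$ in
$B_F^-$. Thus $\NN_{-m}$ has rank $r$ and total Chern class $(1+y)^r$.
This proves (iii), the other sign being symmetric.
\end{proof}

\subsection{Shift operators}\label{shift}
From now on the word \emph{homogeneous} refers to half the cohomological grading.
Let
\[
QH=H^{\mathrm{ev}}_{S^1}(\M;\C)[z,q^{\pm1}],\qquad \deg x=\deg z=\deg q=1 .
\]
Let $*$ be the small equivariant quantum product, in which spheres of class
$\beta$ are weighted by $q^{\cc_1(\beta)}$. It is graded and
$\C[x,z,q^{\pm1}]$-bilinear. For cohomology classes it differs from the cup
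product by terms containing positive powers of $q^k$.

Shift operators are equivariant versions of Seidel's operators \cite{Se}.
They first appeared in algebraic geometry (see \cite{OP,I}). The symplectic
version that we need is due to Liebenschutz-Jones \cite{LJ} and to Gonz\'alez,
Mak and Pomerleano. See \cite[Theorems 1.1 and 1.2]{GMP} with $G=S^1$, and
properties (A)--(C) in the introduction of that paper. It holds for every closed
monotone symplectic manifold with a Hamiltonian circle action.

\begin{theorem}[\cite{GMP,LJ}]\label{shiftthm}
There is a homogeneous $\C[z,q^{\pm1}]$-linear bijection $\Sh\colon QH\to QH$
such that
\[
\Sh\circ x=(x+z)\circ\Sh,\qquad \Sh\circ D=D\circ \Sh ,
\]
where $D=zq\partial_q+\kappa\,*$ is the quantum connection associated with an
integral equivariant extension $\kappa$ of $\cc_1(\M)$.
\end{theorem}

The operator $\Sh$ counts holomorphic sections of the $\M$-bundle over $S^2$
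clutched by the action or its inverse, weighted by their vertical Chern numbers.
Two section classes differ by a class in the fiber. Therefore \emph{the exponents
of $q$ which occur in $\Sh$ are all congruent modulo $k$}.

We fix a normalization. Replacing $\Sh$ by $q^e\Sh$ replaces $\kappa$ by
$\kappa+ex$, so we may assume that $\Sh$ has degree $0$. Write
$\kappa=k\yt+\gamma'x$ and $g_j=\gamma'-ka_j\in\Z$. Then
\begin{equation}\label{signs}
\text{some $g_j$ is positive and some $g_j$ is negative.}
\end{equation}
Indeed, let $U$ and $C(x)$ be the matrices of $\Sh$ and of $\kappa\,*$ in the basis
$1,\kappa,\dots,\kappa^n$. Then $zq\partial_qU+C(x)U=UC(x+z)$. The determinant of
$U$ is a unit of degree $0$ in $\C[x,z,q^{\pm1}]$, hence a constant. Multiplying
by $U^{-1}$ and taking traces gives $\tr C(x)=\tr C(x+z)$. By \eqref{ring}, the
coefficient of $x$ in the linear form $\tr C$ is $\sum_j g_j$. So this sum
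vanishes, and \eqref{signs} follows because the $g_j$ are not all equal.

\section{A lower bound for the index}\label{lower}

If $d$ is small, Lemma~\ref{count} says that $W_F^\pm$ and $B_F^\pm$ have
comparable products. The inequality of arithmetic and geometric means then bounds
the sum of $W_F^\pm$ from below. The bound is useful only if few critical values
are very close to $a_F$ on the relevant side, so we must choose $F$ carefully.
Let
\[
\Lambda(v)=v-1-\log v\qquad(v>0).
\]
This function is nonnegative and convex, and it increases on $[1,\infty)$.

\begin{lemma}\label{select}
Let $a_0\le\dots\le a_n$ be real numbers, not all equal. There are $\mu>0$ and
$i<j$, with $a_i<a_{i+1}$ and $a_{j-1}<a_j$, such that
\[
\Sigma:=\sum_{l>i}\Lambda\Big(\frac{a_l-a_i}{\mu}\Big)
+\sum_{l<j}\Lambda\Big(\frac{a_j-a_l}{\mu}\Big)
<\frac N2\cdot\frac{a_j-a_i}{\mu}-\frac N{100}-\log N .
\]
\end{lemma}

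\begin{proof}
Let $\delta=7/(4N)$. Choose $i<j$ maximizing $(a_j-a_i)/(1+\delta(j-i))$, and let
$\mu$ be the maximum. By rescaling we may take $\mu=1$. Then
\begin{equation}\label{maxi}
a_l-a_{l'}\le1+\delta(l-l')\qquad(l'<l),
\end{equation}
with equality for $(l',l)=(i,j)$. Put $s=\delta(j-i)/2\in(0,7/8)$ and
$\ell=a_j-a_i=1+2s$. We will use the midpoint inequality
$\delta\, G(v)\le\int_{v-\delta/2}^{v+\delta/2}G$ for convex functions $G$.

Suppose first that $i<l<j$, and put $v=\delta(l-i)$. By \eqref{maxi},
\[
a_l-a_i\ge v,\qquad a_j-a_l\ge 2s-v .
\]
In particular $a_i<a_{i+1}$ and $a_{j-1}<a_j$, which is also clear if $j=i+1$.
The index $l$ contributes $g(a_l-a_i)$ to $\Sigma$, where
$g(b)=\Lambda(b)+\Lambda(\ell-b)$. Since $g$ is convex and symmetric about
$\ell/2$, this contribution is at most
\[
G(v):=\max\{g(v),g(2s-v)\}=g(\min\{v,2s-v\}).
\]
The function $G$ is convex on $(0,2s)$. So $\delta$ times the total contribution
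of these indices is at most
\begin{equation}\label{inner}
\int_{\delta/2}^{2s-\delta/2}G
=2\int_{\delta/2}^{s}\Lambda+2\int_{1+s}^{\ell-\delta/2}\Lambda .
\end{equation}

The indices $i$ and $j$ contribute $\Lambda(\ell)$ each. By \eqref{maxi}, an index
$j+e$ or $i-e$ with $e\ge1$ contributes at most $\Lambda(\ell+\delta e)$. By
monotonicity, all these contributions add up to at most
$\Lambda(\ell)+\sum_{e=0}^{n-j+i}\Lambda(\ell+\delta e)$. Since
$\ell+\delta(n-j+i)=11/4-\delta$, this quantity times $\delta$ is at most
\begin{equation}\label{outer}
\int_{\ell-\delta/2}^{\ell+\delta/2}\Lambda
+\int_{\ell-\delta/2}^{11/4-\delta/2}\Lambda
\le 2\int_{\ell-\delta/2}^{\ell}\Lambda+\int_\ell^{11/4}\Lambda .
\end{equation}

Let $I(v)=\int_0^v\Lambda=v^2/2-v\log v$. Adding \eqref{inner} and \eqref{outer}
gives
\[
\delta\Sigma\le 2I(s)-2I(\delta/2)
+\big[I(1+2s)-2I(1+s)+I(1)\big]+I(11/4)-\tfrac12 .
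\]
The bracket equals $\int_0^s\!\int_0^s\Lambda'(1+v+v')\,dv\,dv'$. As $\Lambda'$ is
concave, it is at most $s^2\Lambda'(1+s)\le s^2/2$. We also have
\[
I(11/4)=0.9993\ldots<1,\qquad 2I(\delta/2)>\delta\log(2/\delta)>\delta\log N,
\qquad \frac{\delta N\ell}2=\frac78+\frac{7s}4 .
\]
Therefore
\[
\delta\Big(\Sigma-\frac{N\ell}2+\log N\Big)<f(s)-\frac38,
\qquad f(s):=\frac32s^2-2s\log s-\frac74s .
\]
On $(0,2/3]$ the function $f$ is concave, with $f(0.21)<0.3542$ and
$0<f'(0.21)<0.0014$. Its tangent line at $0.21$ shows that $f<0.355$ there.
On $[2/3,1]$ it is convex and $f(1)<0$, so the same bound holds. Hence
$f(s)-3/8<-0.02<-\delta N/100$, as required.
\end{proof}

\begin{prop}\label{lowerprop}
If $k\le N/2$, then $d^2>Ne^{N/100}$.
\end{prop}

\begin{proof}
Take $\mu,i,j$ from Lemma~\ref{select}, and let $F$ and $F'$ be the fixed
components at levels $a_i$ and $a_j$. By definition,
$\Gamma_F=\sum_l(a_l-a_F)-\varepsilon_F^++\varepsilon_F^-$, and likewise for $F'$.
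Subtracting, and using \eqref{Gamma} and Lemma~\ref{count}(ii), we get
\[
(N-k)(a_j-a_i)
=\varepsilon_F^+-\varepsilon_F^--\varepsilon_{F'}^++\varepsilon_{F'}^-
\le\varepsilon_F^++\varepsilon_{F'}^- .
\]
Parts (i) and (ii) of Lemma~\ref{count} also give
\[
\frac{\varepsilon_F^+}{\mu}
=\sum_{b\in B_F^+}\Lambda\Big(\frac b\mu\Big)
-\sum_{w\in W_F^+}\Lambda\Big(\frac w\mu\Big)+\log\rho_F^+
\le\sum_{l>i}\Lambda\Big(\frac{a_l-a_i}\mu\Big)+\log d,
\]
and similarly for $\varepsilon_{F'}^-$. Thus
$(N-k)(a_j-a_i)/\mu\le\Sigma+2\log d$. Since $N-k\ge N/2$,
Lemma~\ref{select} yields $2\log d>N/100+\log N$.
\end{proof}

\section{Implications of the shift operators: a gap for the index}\label{gap}

\begin{theorem}\label{gapthm}
If $k>N/2$, then $k=n$ or $k=n+1$.
\end{theorem}

We assume $k>N/2$ throughout this section, and set $h=N-k$. In this range the
quantum differential equation is hypergeometric. This lets us compute the shift
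operator in Mellin coordinates and compare the result with its polynomiality.

\subsection{The quantum differential equation}
Put $p=q^k$, $\hbar=kz$ and
\[
\E=H^{\mathrm{ev}}_{S^1}(\M;\C)[\hbar,p^{\pm1}]\subset QH .
\]
This is a left module over the algebra
$\A=\bigoplus_{e\in\Z}p^e\,\C[x,\hbar,D]$, in which $x$ and $\hbar$ are central
and $Dp=p(D+\hbar)$. By Section~\ref{shift}, $S=\Sh^k$ restricts to a bijection
of $\E$ of degree $0$. It commutes with $D$, $p$ and $\hbar$, and
$Sx=(x+\hbar)S$. For a polynomial $f$, let $f^\sigma$ be the result of
substituting $x+\hbar$ for $x$. Define
\[
P(u)=\prod_{j=0}^n(u-g_jx).
\]

We have $D^i1\equiv\kappa^i$ modulo $p$. By homogeneity, the change from
$1,\kappa,\dots,\kappa^n$ to $1,D1,\dots,D^n1$ is unitriangular over
$\C[x,\hbar,p]$. By \eqref{ring}, $P(\kappa)=0$, so $P(D)1$ is divisible by $p$.
It has degree $N$, whereas $p^2$ has degree $2k>N$. Therefore
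\begin{equation}\label{qde}
P(D)1=p\,Q(D)1
\end{equation}
for a polynomial $Q(u)\in\C[x,\hbar,u]$ that is homogeneous of degree $h$.
If $h<0$, then $Q=0$. The operator $P(D)-pQ(D)$ is monic of order $N$ in $D$,
and $1,\dots,D^n1$ is a basis of $\E$ over $\C[x,\hbar,p^{\pm1}]$. Hence
\begin{equation}\label{cyclic}
\E\cong\A\big/\A\big(Q(D)-p^{-1}P(D)\big).
\end{equation}
Since $S1$ has degree $0$, it is a finite sum
\begin{equation}\label{S1}
S1=s_0+\sum_{e\ge1}p^{-e}s_e(D)1,
\end{equation}
where $s_e\in\C[x,\hbar,u]$ is homogeneous of degree $ke$. In particular
$s_0\in\C$. The element $S^{-1}1$ has the same form, with a constant term $s_0'$.

\begin{lemma}\label{indep}
If $Q\neq0$ and $h\ge1$, then $s_0\ne0$ and $Q$ does not depend on $x$.
\end{lemma}

\begin{proof}
Let $\E^-=\sum_{e\ge1}p^{-e}\,\C[x,\hbar,D]\,1$. By \eqref{S1}, both $S$ and
$S^{-1}$ preserve $\E^-$. We claim that, for $f\in\C[x,\hbar,u]$,
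\[
f(D)1\in\E^-\quad\Longleftrightarrow\quad Q\text{ divides }f .
\]
One direction follows from \eqref{qde}. For the other, let $f\neq0$ satisfy
$f(D)1\in\E^-$. By \eqref{cyclic}, $f(D)$ is the term of highest order in $p$ of
some product $X\cdot(Q(D)-p^{-1}P(D))$ with $X\in\A$. If $p^eX_e(D)$ is the
highest term of $X$, then the highest term of the product is $p^eX_e(D)Q(D)$.
So $e=0$ and $f=X_0Q$, which proves the claim.

Now $1=S^{-1}S1\equiv s_0s_0'$ modulo $\E^-$, so $Q$ divides $1-s_0s_0'$. As
$h\ge1$, we get $s_0s_0'=1$. Moreover $S(Q(D)1)=Q^\sigma(D)S1$ lies in $\E^-$ and
is congruent to $s_0Q^\sigma(D)1$. So $Q$ divides $Q^\sigma$. These polynomials
have the same leading term in $x$. Hence $Q^\sigma=Q$, and $Q$ is independent
of $x$.
\end{proof}

In all cases, then, $Q=Q(u,\hbar)$ is independent of $x$.

\begin{lemma}\label{nonres}
$Q(e,1)\ne0$ for every integer $e$. In particular $Q\ne0$ and $h\ge0$.
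\end{lemma}

\begin{proof}
For $\xi\in\Z$ let $\E_\xi=\E/(x-\xi,\hbar-1)\E$. The map $S$ induces isomorphisms
$\E_\xi\cong\E_{\xi-1}$ commuting with $D$ and $p$. Let $D$ act on the formal
Laurent series $\C((p))$ as $p\,\partial_p$. The space of linear maps
$\E_\xi\to\C((p))$ commuting with $D$ and $p$ then has dimension independent
of $\xi$. By \eqref{cyclic}, it is the space of Laurent series $\sum f_ep^e$
such that
\begin{equation}\label{rec}
f_e\prod_j(e-g_j\xi)=f_{e-1}\,Q(e-1,1)\qquad\text{for all }e\in\Z .
\end{equation}
For $\xi=0$, every nonzero solution has lowest exponent $0$. So the dimension is
at most $1$.

Suppose that $Q(e_0,1)=0$ for an integer $e_0$. By \eqref{signs}, for large $\xi$
some of the integers $g_j\xi$ exceed $e_0$ and some do not. Let $e_+$ be the
largest of them, and let $e_-$ be the largest one with $e_-\le e_0$. Starting from
$f_{e_+}=1$, the recursion \eqref{rec} gives a solution supported in
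$[e_+,\infty)$. Starting from $f_{e_-}=1$, it gives a solution supported in
$[e_-,e_0]$; the equation for $e=e_0+1$ holds because $Q(e_0,1)=0$. These two
solutions are independent, a contradiction.
\end{proof}

\subsection{Computing the shift operator}
\begin{proof}[Proof of Theorem~\ref{gapthm}]
By Lemma~\ref{nonres}, it suffices to assume $h\ge1$ and prove that $h=1$.
The field $\C(x,\hbar,u)$ is an $\A$-module under
\[
(Df)(u)=uf(u),\qquad (pf)(u)=\frac{P(u)}{Q(u-\hbar)}\,f(u-\hbar).
\]
The constant function $1$ satisfies \eqref{qde}. So there is an $\A$-linear map
$\E\to\C(x,\hbar,u)$ sending $1$ to $1$. Let $r$ be the image of $S1$.
We describe $r$ in two ways.

First, \eqref{S1} gives
\[
r=s_0+\sum_{e\ge1}s_e(u+e\hbar)\prod_{m=1}^e
\frac{Q(u+(m-1)\hbar)}{P(u+m\hbar)} .
\]
Let $R$ be the ring obtained from $\C[\hbar,u]$ by inverting $u+m\hbar$ for all
$m\ge1$. Each $1/P(u+m\hbar)$ expands as an element of $R[[x^{-1}]]$. Hence
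$r=\sum_i r_ix^{-i}\in R((x^{-1}))$, with $r_i$ homogeneous of degree $i$, and
\begin{equation}\label{div}
r_0-s_0\in QR,\qquad r_i\in QR\quad(i\neq0).
\end{equation}
By Lemma~\ref{nonres}, $Q$ is coprime to every $u+m\hbar$, so it is not a unit
of $R$. Since $s_0\ne0$, we have $r_0\neq0$.

Second, applying $S$ to \eqref{qde} gives $P^\sigma(D)S1=pQ(D)S1$, that is,
\[
\frac{r(u)}{r(u-\hbar)}=\prod_j\frac{u-g_jx}{u-g_jx-g_j\hbar}.
\]
The same equation is satisfied by
\[
\widehat r(u)=\prod_{g_j>0}\ \prod_{m=0}^{g_j-1}(u-g_jx-m\hbar)\ \cdot
\prod_{g_j<0}\ \prod_{m=1}^{|g_j|}(u-g_jx+m\hbar)^{-1}.
\]
Thus $r/\widehat r$ is a periodic rational function of $u$, and so it does not
depend on $u$. Each $j$ with $g_j\ne0$ contributes $-x^{-1}+O(x^{-2})$ to
$\partial_u\log\widehat r$. If $N'>0$ is the number of such $j$, then
\begin{equation}\label{logder}
\partial_ur=\big(-N'x^{-1}+O(x^{-2})\big)\,r .
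\end{equation}

Let $i_0\le0$ be the least index with $r_{i_0}\neq0$. By \eqref{logder},
$\partial_ur_{i_0}=0$, so $r_{i_0}=c\,\hbar^{i_0}$ with $c\in\C^*$. As $\hbar$ is
not invertible in $R$, we have $i_0=0$. The next coefficient of \eqref{logder}
reads $\partial_ur_1=-N'c$. Hence $r_1=-N'c\,u+c'\hbar$, with $c'\in\C$, is a
nonzero linear form. By \eqref{div}, $Q$ divides $r_1$ in $R$, and therefore in
$\C[\hbar,u]$ by coprimality. So $h=\deg Q=1$.
\end{proof}

\section{Classification results}\label{class}

\subsection{Index $n$ and index $n+1$}
For isolated fixed points the next proposition is due to Hattori \cite{H2}
(see also \cite{Li}). Step 1 of the proof is his vanishing argument from \cite{H1}.

\begin{prop}\label{top}
If $k=n+1$, then \textup{(A)} of Theorem~\ref{main} holds. If $k=n$, then
\textup{(B)} holds.
\end{prop}

\begin{proof}
Let $h=N-k\in\{0,1\}$. Put $a_*=\sum_ja_j-\gamma$ and $\LL_*=\LL\otimes t^{a_*}$.
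Consider the virtual equivariant bundle of rank $n$
\[
V=\sum_{j=0}^n\LL\otimes t^{a_j}-1+h\,(\LL_*-\LL_*^2).
\]
We will show that $\Delta=T\M-V$ has zero equivariant Chern character. We work in
the completion of $H^{\mathrm{ev}}_{S^1}(\M)$ with respect to degree, and identify
$t$ with $e^x$.

\smallskip
\emph{Step 1: the indices of $\LL^{-s}$.}
For $s\in\Z$, the equivariant index $\chi(s)=\int_\M e^{-s\yt}\td(T\M)$ lies in
$\Z[t^{\pm1}]$ \cite{AS}. By localization and \eqref{Gamma},
\[
t^{-s\gamma/k}\chi(s)=\sum_Ft^{-s\Gamma_F/k}
\int_F\frac{e^{-sy}\td(TF)}{\prod(1-t^{-w}e^{-\eta})},
\]
where the product runs over the Chern roots $\eta$ of all the $\NN_w$. Let
$\sigma^\pm$ be the sum of $W_F^\pm$, so that $\Gamma_F=\sigma^+-\sigma^-$, and let
$\theta=s/k$. For real $t$, the term of $F$ is
\[
O\big(t^{-\theta\sigma^+-(1-\theta)\sigma^-}\big)\ \text{ as }t\to\infty,
\qquad
O\big(t^{(1-\theta)\sigma^++\theta\sigma^-}\big)\ \text{ as }t\to0^+ .
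\]
So $t^{-s\gamma/k}\chi(s)$ is zero for $0<s<k$, and constant for $s=0$ and $s=k$.
Evaluating at $t=1$ gives $\chi(0)=\tau$ and $\chi(k)=(-1)^n\tau t^\gamma$, where
$\tau\in\Z$ is the Todd genus.

\smallskip
\emph{Step 2: the Todd classes agree.}
Apply \eqref{ring} to $e^{-s\yt}\td(V)$, substitute $\zeta=e^{-v}$, and use the
residue theorem. This gives
\[
\int_\M e^{-s\yt}\td(V)=\frac d{2^h}\big(\Res_{\zeta=0}+\Res_{\zeta=\infty}\big)
\frac{\zeta^{s-1}(1+\zeta t^{-a_*})^h\,d\zeta}{\prod_j(1-\zeta t^{-a_j})}.
\]
Let $0\le s\le n$. The residue at $0$ is $1$ for $s=0$ and vanishes otherwise.
The residue at $\infty$ vanishes unless $h=1$ and $s=n$, in which case it is
$(-1)^nt^{\gamma}$. By Step 1, the class $\td(T\M)-(2^h\tau/d)\td(V)$ pairs to zero
with $e^{-s\yt}$ for $0\le s\le n$. These classes form a $\Q[[x]]$-basis and the
pairing is perfect, as one sees modulo $x$. So the class vanishes. Comparing
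constant terms, we obtain
\begin{equation}\label{todd}
d=2^h\tau,\qquad \td(T\M)=\td(V).
\end{equation}
In the series $\log\big(\eta/(1-e^{-\eta})\big)$, the coefficients of $\eta$ and of
all positive even powers of $\eta$ are nonzero. Hence, equivariantly,
$\ch_1(\Delta)=0$ and $\ch(\Delta)+\ch(\Delta^*)=0$.

\smallskip
\emph{Step 3: the normal bundles.}
Decompose $\Delta|_F=\sum_w\Delta_w\otimes t^w$. The series $e^{wx}$ are linearly
independent, so Step 2 gives
\begin{equation}\label{pm}
\ch(\Delta_w)+\ch(\Delta_{-w}^*)=0\quad\text{for all }w,
\qquad\sum_ww\rk\Delta_w=0 .
\end{equation}
It follows that $\sum_{w<0}w\rk\Delta_w=\sum_{w>0}w\rk\Delta_w=0$. Suppose that
the weight $a_*-a_F$ of $\LL_*|_F$ is nonnegative. Then the negative part of
$V|_F$ comes only from the bundles $\LL\otimes t^{a_j}$ with $a_j<a_F$. So
$\varepsilon_F^-=\sum_{w<0}w\rk\Delta_w=0$. By Lemma~\ref{count}(iii),
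$\ch(\Delta_w)=0$ for $w<0$, and by \eqref{pm} the same holds for $w>0$.
If $a_*-a_F<0$, we argue with the positive part instead. In both cases the
equivariant class $\ch(\Delta)|_F$ does not involve $x$.

\smallskip
\emph{Step 4: the tangent bundles of the fixed components.}
By Step 3, $\ch_m(\Delta)|_F=\lambda y^m$ for some $\lambda\in\Q$. Suppose that
this is nonzero for some $F$ and $m$, so that $1\le m\le n_F$. Write
\[
\ch_m(\Delta)=\sum_{i=0}^m\lambda_i(\yt+a_Fx)^ix^{m-i}.
\]
Restriction to $F$ shows that $\lambda_m=\lambda$ and $\lambda_i=0$ for $i<m$.
The restriction to a point of another fixed component $F'$ is then
$\lambda(a_F-a_{F'})^mx^m\ne0$, which contradicts Step 3. So $\ch(\Delta)$
vanishes on the fixed set, and hence on $\M$.

\smallskip
\emph{Step 5: conclusion.}
We now know that $T\M$ and $V$ have the same weights and the same rational Chern
classes. This gives the formulas for $\cc(\M)$. By $(*)$, the Euler characteristic
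$\int_\M\cc_n$ is at most $n+1$.

If $h=0$, this number is $(n+1)d$, so $d=1$. The nonzero weights at $F$ are the
nonzero differences $a_j-a_F$, as for the linear action on $\C P^n$ with
exponents $a_0,\dots,a_n$.

If $h=1$, it is $d/2$ times the Euler characteristic of the quadric of complex
dimension $n$, which is $n+1$ for odd $n$ and $n+2$ for even $n$. By \eqref{todd},
$d$ is even. So $d=2$ and $n$ is odd. Also $n\ne1$, since a surface has degree $1$.
To identify the weights, take $F$ with $\beta=a_*-a_F\ne0$, and let
$m=\#\{j:a_j=a_*+\beta\}$. The bundle $\NN_{2\beta}$ has rank $m-1$ and total
Chern class $(1+y)^m/(1+2y)$. The coefficient of $y^m$ in this series is $(-1)^m$.
So $y^m|_F=0$, that is,
\[
m\ge n_F+1=\#\{j:a_j=a_*-\beta\}.
\]
As this holds for every such $F$, the multiset $\{a_j-a_*\}$ is symmetric about $0$.
Together with one more zero, it defines a homomorphism $S^1\to SO(n+2)$. The
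induced action on the quadric has the same weights as $V$.
\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem~\ref{main}]
If $k>N/2$, Theorem~\ref{gapthm} and Proposition~\ref{top} give (A) or (B).
If $k\le N/2$, Proposition~\ref{lowerprop} gives $d>\sqrt N\,e^{N/200}$.
For $n\le2$, Poincar\'e duality forces $d=1$. So here $n\ge3$ and $d>2$, and (C)
holds. The three cases are distinguished by $d$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{petrie}]
Since $H^1(\M;\R)=0$, the action is Hamiltonian and $(*)$ holds. The cohomology
ring gives $d=1$ in (i) and $d=2$ in (ii). So we are in case (A) or (B) of
Theorem~\ref{main}, respectively. The formulas hold integrally because
$H^*(\M;\Z)$ has no torsion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{equiv}]
By Morse theory, $\M$ has the integral cohomology groups of $\C P^n$. So (ii) is
equivalent to $d=1$. By Theorem~\ref{main}, each of (i), (ii) and (iii) is
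equivalent to case (A), which implies (iv). Conversely, the weights determine the
integral cohomology ring \cite[Section 3]{T}, so (iv) implies (ii).
\end{proof}

\begin{rmk}
Suppose that $\M$ satisfies $(*)$ and that $\omega$ is K\"ahler. If $d\le2$ or
$k>(n+1)/2$, then Theorem~\ref{main} and the theorem of Kobayashi and Ochiai
\cite{KO} show that $\M$ is biholomorphic to $\C P^n$ or to a quadric.
The action need not be holomorphic.
\end{rmk}

\end{document}
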